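# Malliavin Calculus, Local Asymptotic Normality and the Cutoff Phenomenon for Mean-Field Diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the convergence to equilibrium of $N$ diffusions on a torus that interact through their empirical measure, in both the drift and the diffusion coefficient. When the McKean–Vlasov limit has a globally attracting, linearly stable equilibrium, we prove that the joint law of all particles exhibits cutoff in total variation, at an explicit time and with a window of order one. Inside the window, the likelihood ratio with respect to the invariant law is locally asymptotically normal, which yields a Gaussian profile. No convexity, reversibility or smallness of the interaction is assumed. A smoothing estimate in the proof parallels the approach of Fukasawa and Ogihara to likelihood expansions, in which bounds on transition densities are replaced by $L^2$ estimates for a Malliavin representation of the score. As an application, we obtain cutoff for the noisy Kuramoto model in its whole subcritical phase.

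## 1 Introduction

A sequence of Markov processes exhibits *cutoff* if its distance to equilibrium falls from nearly one to nearly zero in a time that is negligible compared with the mixing time (Diaconis [10]). We consider this phenomenon for the mean-field system

$$dX^i_t=b(X^i_t,\mu^N_t)\,dt+\sigma(X^i_t,\mu^N_t)\,dW^i_t,\qquad \mu^N_t=\frac1N\sum_{j=1}^N\delta_{X^j_t},\tag{1.1}$$

where $W^1,\dots,W^N$ are independent Brownian motions and $N\to\infty$.

For mean-field spin systems, Levin, Luczak and Peres [21] proved cutoff in the high-temperature Curie–Weiss model, and Cuff et al. [7] treated the Potts model. Their proofs reduce the dynamics to finitely many proportions, which is not possible for (1.1). For diffusions, cutoff is known for independent copies (Barrera, Lachaud and Ycart [3]), for the Dyson–Ornstein–Uhlenbeck process (Boursier, Chafaï and Labbé [5]), and for convex potentials with a rigidity property (Chafaï and Fathi [6]). Salez [23] gave a general criterion for non-negatively curved diffusions. Curvature conditions exclude the basic models on a torus, where a convex potential must be constant.

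Two other lines of work concern the long-time behaviour of (1.1). Logarithmic Sobolev inequalities that are uniform in $N$ bound the mixing time by a multiple of $\log N$, but do not locate it; see Bauerschmidt and Bodineau [4] and Delgadino et al. [9]. Quantitative propagation of chaos controls smooth functionals of $\mu^N_t$ (Delarue and Tse [8]) or marginals of $o(N)$ particles (Arnese and Lacker [1]; see Grass, Guillin and Poquet [17] for interacting diffusion coefficients on bounded time intervals). Cutoff concerns all $N$ particles, whose law is in general not close to a product in total variation. To our knowledge, it has remained open even for the noisy Kuramoto model.

This paper has three results, valid whenever the limit equation has a globally attracting, linearly stable equilibrium. First, the dynamics contracts the Kantorovich distance of the Euclidean metric at a rate independent of $N$. Second, near the mixing time, the law of the system satisfies a local asymptotic normality (LAN) expansion around the invariant law. Third, cutoff occurs at time

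$$t_N=\frac{\log N}{2\gamma}+\frac{\kappa}{\gamma}\log\log N,\tag{1.2}$$

where $\gamma$ and $\kappa$ are spectral data of two operators on the one-particle space.

Two steps of the proof have counterparts in asymptotic statistics. Fukasawa and Ogihara [13], building on Jeganathan [19] and Gobet [15], obtained likelihood expansions without Aronson-type density bounds. They write the score as the conditional expectation of a Skorokhod integral and estimate it in $L^2$. Here density bounds deteriorate exponentially with $N$, but the same $L^2$ estimate, with the initial configuration as parameter, is independent of $N$. It also gives Hilbert–Schmidt bounds on higher derivatives of the semigroup. These bounds allow us to replace the perturbation of each particle by any other one that has the same effect on that particle's law (Lemma 3.1), which is the main new step. To identify the limit, we follow [13] and Gloter and Gobet [14] in passing to an augmented experiment whose central sequence is asymptotically observable; see also Le Cam and Yang [20].

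Some other ingredients have precedents. Kantorovich contraction was used to prove cutoff by Barbour, Brightwell and Luczak [2]. Eberle [11] proved dimension-free contraction for weak interactions in an $\ell^1$-type metric. Gonçalves et al. [16] derived a Gaussian profile for an exclusion process by comparison with product measures.

Section 2 states the results. Section 3 contains the $L^2$ estimates and the proof of contraction, and Section 4 proves the LAN property and cutoff. Estimates for the limit equation and for couplings are proved in the appendices.

## 2 Main results

### 2.1 The model and its limit

Let $\mathbb T^d=\mathbb R^d/(2\pi\mathbb Z)^d$. We regard functions on the torus as periodic functions and lift processes to $\mathbb R^d$. We write $\langle\varphi,\eta\rangle$ for the pairing of a function with a distribution, and $H^k_0$ for the elements of the Sobolev space $H^k(\mathbb T^d)$ with zero mass.

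**Assumption (A1).** There is a smooth $K:\mathbb T^d\times\mathbb T^d\to\mathbb R^q$ such that
$$b(x,\mu)=b(x,K(x,\mu)),\qquad \sigma(x,\mu)=\sigma(x,K(x,\mu)),\qquad K(x,\mu)=\langle K(x,\cdot),\mu\rangle .$$
The functions $b:\mathbb T^d\times\mathbb R^q\to\mathbb R^d$ and $\sigma:\mathbb T^d\times\mathbb R^q\to\mathbb R^{d\times d}$ on the right are smooth and bounded together with their derivatives. The matrix $a=\sigma\sigma^\top$ is uniformly positive definite.

Let $P_t$ be the semigroup of (1.1) on $(\mathbb T^d)^N$, $\mathcal L$ its generator, and $\pi_N$ its unique invariant law. Put
$$L_\mu\varphi=b(\cdot,\mu)\cdot\nabla\varphi+\tfrac12a(\cdot,\mu):\nabla^2\varphi,\qquad L'_\mu[\eta]=\partial_\lambda L_{\mu+\lambda\eta}\big|_{\lambda=0}.$$
The limit equation and the equation for a tagged particle are

$$\partial_t\mu_t=L^*_{\mu_t}\mu_t,\qquad \partial_t\nu_t=L^*_{\mu_t}\nu_t .\tag{2.1}$$

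**Assumption (A2).** The first equation in (2.1) has a stationary solution $\mu_\infty$, and $\mu_t\to\mu_\infty$ weakly for every initial probability measure $\mu_0$.

By ellipticity, $\mu_\infty$ has a smooth positive density, which we denote by the same symbol. On distributions of zero mass, define
$$\mathcal A_0=L^*_{\mu_\infty},\qquad B\eta=L'_{\mu_\infty}[\eta]^*\mu_\infty,\qquad \mathcal A=\mathcal A_0+B,\qquad \mathbb A=\operatorname{diag}(\mathcal A,\mathcal A_0).$$
Thus $\mathcal A$ is the linearization of the limit equation, and $\mathcal A_0$ describes one particle in the equilibrium field. The operator $B$ has a smooth kernel. Both $\mathcal A$ and $\mathcal A_0$ are lower-order perturbations of a self-adjoint elliptic operator, so they generate analytic semigroups and have discrete, non-empty spectra. The eigenvalues of $\mathcal A_0$ have negative real parts by Doeblin's theorem.

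**Assumption (A3).** All eigenvalues of $\mathcal A$ have negative real parts.

Let $-\gamma$ be the largest real part of an eigenvalue of $\mathbb A$. Let $\kappa+1$ be the largest size of a Jordan block among the eigenvalues with that real part. The spectral decomposition and parabolic smoothing give, for all $k\in\mathbb Z$,

$$\|e^{t\mathbb A}\|_{H^k_0\to H^k_0}\le C_k\vartheta(t),\qquad \vartheta(t)=(1+t)^\kappa e^{-\gamma t}.\tag{2.2}$$

For a product initial law $\boldsymbol\nu=\nu_1\otimes\dots\otimes\nu_N$, let $\mu_t$ solve (2.1) with $\mu_0=N^{-1}\sum_i\nu_i$. Let $\nu_i(t)$ solve the second equation with $\nu_i(0)=\nu_i$. By linearity, $\mu_t=N^{-1}\sum_i\nu_i(t)$. Deterministic initial configurations correspond to $\nu_i=\delta_{x_i}$.

### 2.2 Contraction uniformly in the number of particles

Let $\mathcal W$ be the Kantorovich distance of order one for the Euclidean metric of $(\mathbb T^d)^N$. This metric is not normalized, so the diameter is of order $\sqrt N$.

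**Theorem 2.1.** *Assume (A1)–(A3), and let $0<c<\gamma$. There are $C$ and $N_0$ such that, for $N\ge N_0$, $t\ge0$ and all probability measures $Q,Q'$,*
$$\mathcal W(QP_t,Q'P_t)\le Ce^{-ct}\,\mathcal W(Q,Q').\tag{2.3}$$
*Moreover, for every product law $\boldsymbol\nu$,*
$$\mathcal W\big(\boldsymbol\nu P_t,\otimes_i\nu_i(t)\big)\le C,\qquad \mathcal W(\pi_N,\mu_\infty^{\otimes N})\le C.\tag{2.4}$$

### 2.3 The LAN property near equilibrium

The adjoints $\mathcal A^*$ and $\mathcal A_0^*$ act on functions modulo constants. We always choose the representative with zero $\mu_\infty$-mean. Let
$$\Gamma f=-\operatorname{div}\big(\mu_\infty\,a(\cdot,\mu_\infty)\nabla f\big),\qquad \mathcal C=\int_0^\infty e^{s\mathcal A}\,\Gamma\,e^{s\mathcal A^*}ds,$$
and define $\mathcal C_0$ in the same way from $\mathcal A_0$.

**Lemma 2.1.** *Assume (A1)–(A3). Then $\mathcal C_0f=\mu_\infty f$. The operator $\mathcal C$ is symmetric and positive, and it extends to an isomorphism from $H^k/\mathbb R$ onto $H^k_0$ for every $k$.*

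The proof is in Appendix A. For a product law $\boldsymbol\nu$ and $t>0$, define
$$f_i=\mathcal C^{-1}(\mu_t-\mu_\infty)+\frac{\nu_i(t)-\mu_t}{\mu_\infty},\qquad V_N(\mathbf y)=\sum_{i=1}^Nf_i(y_i),$$
$$\rho_N(t,\boldsymbol\nu)^2=N\big\langle\mathcal C^{-1}(\mu_t-\mu_\infty),\mu_t-\mu_\infty\big\rangle+\sum_{i=1}^N\int\frac{(\nu_i(t)-\mu_t)^2}{\mu_\infty}\,dx .\tag{2.5}$$
The first term measures the displacement of the empirical measure. The second measures what individual particles remember of their initial positions.

We consider sequences of times $s_N\to\infty$ and product laws $\boldsymbol\nu=\boldsymbol\nu_N$ that satisfy the following condition.

**Condition (B).** For every fixed $T\ge0$ and $k$, we have $\max_i\|\nu_i(s_N-T)-\mu_\infty\|_{H^k}=O(N^{-1/2})$.

**Theorem 2.2.** *Assume (A1)–(A3) and (B). Let $V_N$ and $\rho_N$ be taken at time $s_N$. Then*
$$\log\frac{d(\boldsymbol\nu P_{s_N})}{d\pi_N}-V_N+\frac12\rho_N^2\to0\quad\text{in }\pi_N\text{-probability}.$$
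*Along every subsequence on which $\rho_N\to\rho$, the law of $V_N$ under $\pi_N$ converges to $\mathcal N(0,\rho^2)$. Moreover,*
$$\|\boldsymbol\nu P_{s_N}-\pi_N\|_{\rm TV}-\operatorname{erf}(\rho_N/\sqrt8)\to0 .$$

Here $\|Q-Q'\|_{\rm TV}=\sup_A|Q(A)-Q'(A)|$.

### 2.4 Cutoff

Let $d_N(t)=\sup_{\mathbf x}\|P_t(\mathbf x,\cdot)-\pi_N\|_{\rm TV}$, and let $t_N$ be given by (1.2).

**Theorem 2.3.** *Assume (A1)–(A3). For each $s\in\mathbb R$, Condition (B) holds with $s_N=t_N+s$ for every sequence of product laws. There are constants $0<A_1\le A_2<\infty$ such that, for all $s$,*
$$\operatorname{erf}(A_1e^{-\gamma s})\le\liminf_{N\to\infty}d_N(t_N+s)\le\limsup_{N\to\infty}d_N(t_N+s)\le\operatorname{erf}(A_2e^{-\gamma s}).$$
*In particular, the mixing time at any level $\varepsilon\in(0,1)$ is $t_N+O(1)$. If $-\gamma$ is the only eigenvalue of $\mathbb A$ with real part $-\gamma$, then one can take $A_1=A_2$.*

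**Example 2.1 (Gradient systems).** Let $\sigma=\sqrt2I$ and $b(\cdot,\mu)=-\nabla\psi_0-\nabla\psi_1*\mu$, where $\psi_0,\psi_1$ are smooth and $\psi_1$ is even. Suppose that the free energy
$$\int\mu\log\mu+\langle\psi_0,\mu\rangle+\tfrac12\langle\psi_1*\mu,\mu\rangle$$
has a unique critical point $\mu_\infty$. Suppose also that its Hessian $\mathcal H\eta=\eta/\mu_\infty+\psi_1*\eta$ is nondegenerate on $H^0_0$.

The free energy is a strict Lyapunov function and trajectories are precompact, so (A2) holds. Since $\mu_\infty$ is the minimizer, $\mathcal H$ is positive. The operator $\mathcal A=-\frac12\Gamma\mathcal H$ is symmetric and negative for $\langle\mathcal H\cdot,\cdot\rangle$, and $\mathcal A_0$ is symmetric in $L^2(1/\mu_\infty)$. Hence (A3) holds, the spectrum is real, $\kappa=0$ and $\mathcal C^{-1}=\mathcal H$. For some $A>0$,
$$d_N\Big(\frac{\log N}{2\gamma}+s\Big)\to\operatorname{erf}(Ae^{-\gamma s}).$$

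**Example 2.2 (Noisy Kuramoto model).** On the circle, let
$$dX^i_t=-\frac\beta N\sum_j\sin(X^i_t-X^j_t)\,dt+\sqrt2\,dW^i_t,\qquad \beta<2 .$$
Critical points correspond to solutions $r\ge0$ of $r=I_1(\beta r)/I_0(\beta r)$, where $I_0,I_1$ are modified Bessel functions. Since $0<I_1(u)/I_0(u)<u/2$ for $u>0$ and this ratio is odd, the uniform law is the only one.

The eigenvalues of $\mathcal A_0$ are $-n^2$, $n\ge1$. Those of $\mathcal A$ are $-(1-\beta/2)$ and $-n^2$, $n\ge2$. Cutoff therefore occurs at $\log N/(2-\beta)$ for $0\le\beta<2$. For $\beta<0$ it occurs at $\frac12\log N$: repulsion speeds up the empirical measure, but not the loss of individual memory.

**Remark 2.1.** The theorems do not cover critical parameters, several equilibria, singular kernels or degenerate noise.

## 3 Malliavin calculus and $L^2$ regularity uniformly in $N$

From now on we assume (A1)–(A3). Constants never depend on $N$. Those written $C_T$ or $O_T$ may depend on a time horizon $T$, and those written $C$ do not. We denote by $\|\cdot\|_p$ the norm of $L^p(\Omega)$ and by $|\cdot|$ the Hilbert–Schmidt norm of a tensor. For a function $F$ on $(\mathbb T^d)^N$, put
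$$[F]_r=\sum_{l=1}^r\sup|\nabla^lF|.$$

### 3.1 The score and its consequences

Let $g$ be an entry of $b$, $\sigma$ or $a$, and put $g_i(\mathbf x)=g(x_i,N^{-1}\sum_j\delta_{x_j})$. Then $|\nabla_{j_1}\cdots\nabla_{j_r}g_i|\le C_rN^{-m}$, where $m$ is the number of distinct indices among $j_1,\dots,j_r$ other than $i$. For $r\ge1$, these bounds have bounded sums both over $i$ and over $(j_1,\dots,j_r)$. Schur's test gives

$$\big\|(\nabla_{j_1}\cdots\nabla_{j_r}g_i)_{i;\,(j_1,\dots,j_r)}\big\|_{\rm op}\le C_r .\tag{3.1}$$

The next proposition is the counterpart of Propositions 3.1 and 3.2 of [13].

**Proposition 3.1.** *For $0<t\le1$, the transition density $p_t(\mathbf x,\mathbf y)$ satisfies*
$$\int\big|z\cdot\nabla_{\mathbf x}\sqrt{p_t(\mathbf x,\mathbf y)}\big|^2d\mathbf y\le\frac Ct|z|^2,\qquad z\in\mathbb R^{Nd}.$$
*For every bounded measurable $F$ with values in a Euclidean space of any dimension,*
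$$|\nabla P_tF|^2\le\frac Ct\,P_t|F|^2.\tag{3.2}$$
*Moreover, $[P_sF]_1\le e^{Cs}[F]_1$ for smooth $F$ and $s\ge0$.*

*Proof.* Let $Z_s$ be the derivative of $X_s$ with respect to $X_0=\mathbf x$ in the direction $z$. Itô's formula and (3.1) give $E|Z_s|^2\le e^{Cs}|z|^2$, which proves the last assertion.

Put $u^i_s=t^{-1}\sigma(X^i_s,\mu^N_s)^{-1}Z^i_s$ for $s\le t$. The Malliavin derivative satisfies $\langle DX_t,u\rangle=Z_t$. Duality with the Skorokhod integral $\delta$ gives the Bismut–Elworthy–Li formula [12]
$$z\cdot\nabla P_tF(\mathbf x)=E[F(X_t)\delta(u)].$$
Thus the score $z\cdot\nabla_{\mathbf x}\log p_t(\mathbf x,\mathbf y)$ equals $E[\delta(u)\mid X_t=\mathbf y]$. Since $u$ is adapted, $E[\delta(u)^2]\le C|z|^2/t$. Jensen's inequality gives the first assertion, and the Cauchy–Schwarz inequality gives (3.2) for scalar $F$. Summing over components gives the general case. ∎

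**Proposition 3.2.** *For $0<t\le1$, we have $[P_tF]_3\le Ct^{-1}[F]_1$ and $[P_tF]_3\le Ct^{-3/2}\sup|F|$.*

*Proof.* Let $F$ be smooth and $F_s=P_sF$. By Leibniz's rule, the commutator $\nabla^r\mathcal LF_s-\mathcal L\nabla^rF_s$ is a finite sum of terms
$$\sum_i\nabla^lb_i\cdot\nabla_i\nabla^{r-l}F_s,\qquad \sum_i\nabla^la_i:\nabla_i^2\nabla^{r-l}F_s,\qquad 1\le l\le r,$$
up to permutations of indices. By (3.1), its norm is at most $C[F_s]_{r+1}$. Differentiate Duhamel's formula
$$\nabla^rF_t=P_t\nabla^rF+\int_0^tP_{t-s}\big(\nabla^r\mathcal LF_s-\mathcal L\nabla^rF_s\big)ds$$
and apply (3.2). Doing this for each order up to $r$, and using $[F_t]_1\le C[F]_1$, we obtain
$$[F_t]_{r+1}\le Ct^{-1/2}[F]_r+C\int_0^t(t-s)^{-1/2}[F_s]_{r+1}\,ds .$$
The singular Gronwall inequality [18, §7.1] yields $[P_tF]_{r+1}\le Ct^{-1/2}[F]_r$. Both assertions follow from the semigroup property and (3.2). ∎

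The next lemma says that perturbations which leave each one-particle law unchanged to first order have almost no effect on the interacting system.

**Lemma 3.1.** *Let $\omega^1,\dots,\omega^N$ be independent. Let $Y^j,U^j\in\mathbb R^d$ be functions of $\omega^j$ such that*
$$E[\nabla\varphi(Y^j)\cdot U^j]=0\quad\text{for all }\varphi\in C^\infty(\mathbb T^d).\tag{3.3}$$
*Let $G$ be a random vector in $\mathbb R^{Nd}$. Suppose that for each $j$ there is a function $G^{[j]}$ of $(\omega^i)_{i\ne j}$ with $\|G-G^{[j]}\|_4\le MN^{-1/2}$. Then, for smooth $F$,*
$$\big|E[\nabla F(Y+G)\cdot U]\big|\le(M+M^2)N^{-1/2}[F]_3\Big(\sum_j\|U^j\|_4^2\Big)^{1/2}.$$

*Proof.* Conditioning on $(\omega^i)_{i\ne j}$ and using (3.3), we get $E[\nabla_jF(Y+G^{[j]})\cdot U^j]=0$. Put $R_j=G-G^{[j]}$, and expand $\nabla_jF(Y+G^{[j]})$ around the point $Y+G$, which does not depend on $j$. Summing over $j$ gives
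$$\big|E[\nabla F(Y+G)\cdot U]\big|\le E\Big|\sum_j\nabla\nabla_jF(Y+G)[R_j,U^j]\Big|+[F]_3\sum_jE\big[|R_j|^2|U^j|\big].$$
The first sum is a Hilbert–Schmidt inner product with $\nabla^2F$. It is therefore at most $[F]_2(\sum_j|R_j|^2|U^j|^2)^{1/2}$, whose expectation is at most $MN^{-1/2}[F]_2(\sum_j\|U^j\|_4^2)^{1/2}$. The second term is at most $M^2N^{-1}[F]_3\sum_j\|U^j\|_2$, and the Cauchy–Schwarz inequality completes the proof. ∎

### 3.2 First-order perturbations

Fix $T\ge1$. Let $\omega^i=(\xi^i,z^i,W^i)$ be independent. Here $\xi^i$ has law $\nu_i$ on the torus, $z^i\in\mathbb R^d$ is bounded, and $(\xi^i,z^i)$ is independent of $W^i$. Let $h_i:[0,T]\times\mathbb T^d\to\mathbb R^d$ be smooth functions. We use the following processes.

* $X$ solves (1.1) with $X^i_0=\xi^i$.
* $\bar X^i$ solves $d\bar X^i_s=b(\bar X^i_s,\mu_s)ds+\sigma(\bar X^i_s,\mu_s)dW^i_s$ with $\bar X^i_0=\xi^i$. Its law at time $s$ is $\nu_i(s)$.
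* $X^{[j]}$ is the system of particles $i\ne j$ obtained by deleting the $j$-th atom from the empirical measure in (1.1).
* $X^\lambda$ solves (1.1) with initial values $\xi^i+\lambda z^i$ and with $W^i$ replaced by $W^i+\lambda\int_0^\cdot h_i(s,\bar X^i_s)ds$. We put $Z=\partial_\lambda X^\lambda|_{\lambda=0}$.

Let $\zeta_i=\sup|z^i|+\sup|h_i|$. For $\zeta$, $\eta$ and test functions, a bar denotes the average over $i$.

**Lemma 3.2.** *There are processes $\bar Z^i$, each a function of $\omega^i$ alone, such that the following hold for $s\le T$ and each fixed $p\ge2$.*

1. *$\|X^i_s-\bar X^i_s\|_p\le C_TN^{-1/2}$, and $\|X^i_s-X^{[j],i}_s\|_p\le C_TN^{-1}$ for $i\ne j$.*
2. *$\|\bar Z^i_s\|_p\le C_T(\zeta_i+\bar\zeta)$, and $E|Z_s-\bar Z_s|^2\le C_TN^{-1}\sum_i\zeta_i^2$.*
3. *If $\max_i\zeta_i\le\zeta\le1$, then $\|X^{1,i}_s-X^i_s-Z^i_s\|_p\le C_T\zeta^2$.*
4. *The distributions defined by $\langle\varphi,\eta_i(s)\rangle=E[\nabla\varphi(\bar X^i_s)\cdot\bar Z^i_s]$ satisfy*
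$$\partial_s\eta_i=L^*_{\mu_s}\eta_i+L'_{\mu_s}[\bar\eta]^*\nu_i(s)-\operatorname{div}\big(\nu_i(s)\,\sigma(\cdot,\mu_s)h_i\big),\tag{3.4}$$
*with $\langle\varphi,\eta_i(0)\rangle=E[\nabla\varphi(\xi^i)\cdot z^i]$.*

The proof is in Appendix B. By Point 1, the hypothesis on $G$ in Lemma 3.1 holds with $M=C_T$ for $G=X_T-\bar X_T$. Indeed, let $G^{[j]}$ have $j$-th component zero and $i$-th component $X^{[j],i}_T-\bar X^i_T$ for $i\ne j$. Then $G-G^{[j]}$ has one component of order $N^{-1/2}$, and the others are of order $N^{-1}$.

**Lemma 3.3.** *Let $k>d/2+4$. For a solution of (2.1) with probability measures as initial data, put $u_t=(\mu_t-\mu_\infty,\nu_t-\mu_t)$.*

1. *$\|u_t\|_{H^k}\le C_k\vartheta(t)$ for $t\ge1$. If $-\gamma$ is the only eigenvalue of $\mathbb A$ with real part $-\gamma$, then $u_t/\vartheta(t)$ converges in $H^k$ as $t\to\infty$, uniformly in $(\mu_0,\nu_0)$.*
2. *If $\|u_0\|_{H^k}$ is small enough, then $\|u_t-e^{t\mathbb A}u_0\|_{H^k}\le C_k\vartheta(t)\|u_0\|_{H^k}^2$ for $t\ge0$.*
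3. *If all $h_i$ vanish, then $\|\eta_i(t)\|_{H^k}\le C_k\vartheta(t)(\zeta_i+\bar\zeta)$ for $t\ge1$.*

The proof is in Appendix A.

### 3.3 Proof of Theorem 2.1

Fix $\mathbf x$ and $z\in\mathbb R^{Nd}$. In Section 3.2, take $\xi^i=x_i$, $z^i=z_i$ and $h_i=0$. Then
$$z\cdot\nabla P_TF(\mathbf x)=E[\nabla F(X_T)\cdot Z_T].$$
By Lemma 3.3, for $T$ larger than a constant we have $\nu_i(T)\ge\frac12\min\mu_\infty$ for all $\mathbf x$ and $i$. The vector fields
$$v_i=-\frac{\nabla\Delta^{-1}\eta_i(T)}{\nu_i(T)}$$
then satisfy $\sup|v_i|\le C\vartheta(T)(\zeta_i+\bar\zeta)$ and
$$E[\nabla\varphi(\bar X^i_T)\cdot v_i(\bar X^i_T)]=\langle\varphi,\eta_i(T)\rangle .$$
Hence $U^i=\bar Z^i_T-v_i(\bar X^i_T)$ satisfies (3.3) with $Y=\bar X_T$. Decompose
$$Z_T=\big(v_i(\bar X^i_T)\big)_i+U+(Z_T-\bar Z_T).$$
We bound the first term directly, the second by Lemma 3.1, and the third by Lemma 3.2(2). Since $\sum_i(\zeta_i+\bar\zeta)^2\le4|z|^2$, this gives
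$$[P_TF]_1\le C\vartheta(T)[F]_1+C_TN^{-1/2}[F]_3 .$$
Replacing $F$ by $P_1F$ and using Proposition 3.2, we get
$$[P_{T+1}F]_1\le\big(C\vartheta(T)+C_TN^{-1/2}\big)[F]_1 .$$

Choose first $T$ and then $N_0$ so that the factor is at most $e^{-c(T+1)}$ for $N\ge N_0$. Iterating, and using the last assertion of Proposition 3.1 on the remaining time interval, we obtain $[P_tF]_1\le Ce^{-ct}[F]_1$. Kantorovich duality gives (2.3).

Next put $Q_t=\otimes_i\nu_i(t)$. Lemma 3.2(1), applied with initial law $Q_r$, gives $\mathcal W(Q_rP_s,Q_{r+s})\le C$ for $s\le1$. With $n=\lfloor t\rfloor$, the triangle inequality and (2.3) yield
$$\mathcal W(Q_0P_t,Q_t)\le\sum_{m=0}^{n-1}Ce^{-c(t-m-1)}\mathcal W(Q_mP_1,Q_{m+1})+\mathcal W(Q_nP_{t-n},Q_t)\le C .$$
This is the first bound in (2.4). The second follows by taking $\nu_i=\mu_\infty$ and letting $t\to\infty$. ∎

## 4 The LAN property and cutoff

### 4.1 Proof of Theorem 2.2

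Write $t=s_N$ and $e_i=\nu_i(t)-\mu_\infty$. By (B), $\rho_N$ is bounded, so we may pass to a subsequence on which $\rho_N\to\rho$. Fix $c\in(0,\gamma)$, a large $k$, and $T\ge1$. We let $N\to\infty$ first and $T\to\infty$ afterwards.

For an $N$-tuple $\eta$, put $\mathbb A_N\eta=(\mathcal A_0\eta_i+B\bar\eta)_i$. This operator acts as $\mathcal A$ on constant tuples, and componentwise as $\mathcal A_0$ on tuples with zero average. Let $f(s)=e^{s\mathbb A_N^*}f$, that is,
$$f_i(s)=e^{s\mathcal A^*}\bar f+e^{s\mathcal A_0^*}(f_i-\bar f).$$
By Lemma 2.1, (2.2) and (B), we have $\|f_i(s)\|_{H^k}\le Ce^{-cs}N^{-1/2}$, and
$$\int_0^\infty e^{s\mathbb A_N}\Gamma f(s)\,ds=(e_i)_i,\qquad \int_0^\infty\sum_i\langle f_i(s),\Gamma f_i(s)\rangle\,ds=\sum_i\langle f_i,e_i\rangle=\rho_N^2.\tag{4.1}$$

**Step 1: two perturbations of one system.** In Section 3.2, let the $\xi^i$ have law $\mu_\infty$. Then $\mu_s=\nu_i(s)=\mu_\infty$ for this system, and (3.4) becomes
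$$\partial_s\eta=\mathbb A_N\eta-\big(\operatorname{div}(\mu_\infty\sigma h_i)\big)_i .$$
In the rest of the proof, $\nu_i(\cdot)$ refers to the initial law $\boldsymbol\nu$ of the theorem.

The first perturbation changes the initial law. Put $\tilde e_i=\nu_i(t-T)-\mu_\infty$. As in Moser [22], the flow of the vector field
$$-\frac{\nabla\Delta^{-1}\tilde e_i}{\mu_\infty+r\tilde e_i},\qquad 0\le r\le1,$$
carries $\mu_\infty$ to $\nu_i(t-T)$. Let $z^i$ be the displacement of $\xi^i$ under this flow, so that $|z^i|\le C_TN^{-1/2}$. Take $h_i=0$, and denote the resulting $X^1,\bar Z,\eta$ by $X',\bar Z',\eta'$. Theorem 2.1 gives
$$\mathcal W\big(\boldsymbol\nu P_t,\operatorname{Law}X'_T\big)+\mathcal W\big(\pi_N,\operatorname{Law}X_T\big)\le Ce^{-cT}.\tag{4.2}$$
By Taylor's formula, $|\langle\varphi,\eta'_i(0)-\tilde e_i\rangle|\le C_TN^{-1}\sup|\nabla^2\varphi|$. Since $e^{T\mathbb A}$ is smoothing, Lemma 3.3(2) yields
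$$\|\eta'_i(T)-e_i\|_{H^k}\le C_TN^{-1}.\tag{4.3}$$

The second perturbation shifts the noise. Take $z^i=0$ and
$$h_i(s,\cdot)=\sigma(\cdot,\mu_\infty)^\top\nabla f_i(T-s),$$
and write $X'',\bar Z'',\eta''$. The source term in (3.4) is then $\Gamma f_i(T-s)$. Thus $\eta''(T)=\int_0^Te^{s\mathbb A_N}\Gamma f(s)ds$, and (4.1) gives
$$\|\eta''_i(T)-e_i\|_{H^k}\le Ce^{-cT}N^{-1/2}.\tag{4.4}$$

In both cases $\max_i\zeta_i=O_T(N^{-1/2})$. By Lemma 3.2(2) and (3),
$$\|X'_T-X_T-\bar Z'_T\|_2+\|X''_T-X_T-\bar Z''_T\|_2\le C_TN^{-1/2}.\tag{4.5}$$

**Step 2: the two perturbations have nearly the same law.** Put
$$v_i=-\frac{\nabla\Delta^{-1}(\eta_i'(T)-\eta''_i(T))}{\mu_\infty},\qquad U^i=\bar Z'^i_T-\bar Z''^i_T-v_i(\bar X^i_T).$$
Then (3.3) holds with $Y=\bar X_T$, and $\|U^i\|_4\le C_TN^{-1/2}$. By (4.3) and (4.4),
$$\Big(\sum_i\sup|v_i|^2\Big)^{1/2}\le Ce^{-cT}+C_TN^{-1/2}.$$

For $0\le r\le1$, the vector $G=X_T-\bar X_T+\bar Z''_T+rU$ satisfies the hypothesis of Lemma 3.1 with $M=C_T$. To see this, note that only the $j$-th component of $\bar Z''_T+rU$ depends on $\omega^j$, and that this component is of order $N^{-1/2}$. Therefore
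$$\Big|\frac d{dr}E\big[F(X_T+\bar Z''_T+rU)\big]\Big|\le C_TN^{-1/2}[F]_3 .$$
Integrating in $r$ and using (4.5), we obtain
$$\big|E[F(X'_T)]-E[F(X''_T)]\big|\le Ce^{-cT}[F]_1+C_TN^{-1/2}[F]_3 .\tag{4.6}$$

**Step 3: comparison with the augmented experiment.** Let
$$M_N=\sum_i\int_0^Th_i(s,\bar X^i_s)\cdot dW^i_s,\qquad \mathcal E_N=\exp\big(-M_N-\tfrac12\langle M_N\rangle\big).$$
By (4.1), $E[M_N^2]=\rho_N^2+O(e^{-cT})$. The summands of $M_N$ are independent, with fourth moments $O_T(N^{-2})$. Hence $M_N$ is asymptotically centered normal with that variance, and $\langle M_N\rangle-E[M_N^2]\to0$ in probability.

By Girsanov's theorem, the law of $X''$ under the density $\mathcal E_N$ is the law of $X$. For $0\le F\le1$ and $\alpha>0$, it follows that
$$E[F(X''_T)]-\alpha E[F(X_T)]\le E[(1-\alpha\mathcal E_N)_+].$$
With $\mathcal N$ a standard normal variable, put
$$\Psi_\alpha(\rho)=E\big[(1-\alpha e^{-\rho\mathcal N-\rho^2/2})_+\big]=E\big[(e^{\rho\mathcal N-\rho^2/2}-\alpha)_+\big].$$

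Fix $\tau\in(0,1]$, and apply (4.2), (4.6) and the last inequality to $P_\tau F$. Proposition 3.2 bounds $[P_\tau F]_3$ uniformly over measurable $0\le F\le1$. Letting $N\to\infty$ and then $T\to\infty$, we get
$$\limsup_N\sup_{0\le F\le1}\big(\boldsymbol\nu P_{t+\tau}F-\alpha\,\pi_NF\big)\le\Psi_\alpha(\rho).$$

The sequence $t-\tau$ also satisfies (B), so the same bound applies to it. By Lemma 3.3(2) and (B),
$$|\rho_N(t-\tau,\boldsymbol\nu)^2-\rho_N(t,\boldsymbol\nu)^2|\le C\tau+o(1).$$
We may therefore let $\tau\to0$. For $\Lambda_N=d(\boldsymbol\nu P_t)/d\pi_N$, this yields
$$\limsup_N\int(\Lambda_N-\alpha)_+\,d\pi_N\le\Psi_\alpha(\rho)\qquad(\alpha>0).\tag{4.7}$$

**Step 4: the central sequence is observable.** Put $g_i(s)=f_i(T-s)$. Then $\partial_sg_i=-L_{\mu_\infty}g_i-B^*\bar g$, where
$$B^*g(y)=\langle L'_{\mu_\infty}[\delta_y-\mu_\infty]g,\mu_\infty\rangle .$$
Itô's formula gives
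$$V_N(X_T)=\sum_ig_i(0,\xi^i)+\sum_i\int_0^T\nabla g_i(s,X^i_s)\cdot\sigma(X^i_s,\mu^N_s)\,dW^i_s+\int_0^TD_s\,ds .$$
Taylor expansion of $L_{\mu^N_s}$ around $\mu_\infty$ shows that
$$D_s=\langle Y_s,\mu^N_s-\mu_\infty\rangle+O\big(N^{1/2}\|\mu^N_s-\mu_\infty\|^2_{H^{-k}}\big),$$
where
$$Y_s(y)=\sum_i\big\langle L'_{\mu_\infty}[\delta_y]g_i(s),\,\delta_{X^i_s}-\mu_\infty\big\rangle .$$

If $X^i$ is replaced by $\bar X^i$, then $Y_s$ and $\mu^N_s-\mu_\infty$ become sums of independent centered variables in $H^k$ and $H^{-k}$. Their terms have sizes $O(N^{-1/2})$ and $O(N^{-1})$, respectively. Lemma 3.2(1) controls the replacement, so
$$E\|Y_s\|^2_{H^k}\le C_T,\qquad E\|\mu^N_s-\mu_\infty\|^2_{H^{-k}}\le C_TN^{-1}.$$
Thus $E|D_s|\le C_TN^{-1/2}$. The martingale term differs from $M_N$ by $O_T(N^{-1/2})$ in $L^2$. The first sum is centered and has variance at most $Ce^{-2cT}$. Hence
$$E|V_N(X_T)-M_N|\le Ce^{-cT}+C_TN^{-1/2}.$$

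Next, (4.5) and Lemma 3.2 give, in $L^1$,
$$V_N(X'_T)-V_N(X_T)=\sum_i\nabla f_i(\bar X^i_T)\cdot\bar Z'^i_T+O_T(N^{-1/2}).$$
The terms on the right are independent and of size $O_T(N^{-1})$. By (4.3) and (4.1), their total mean is
$$\sum_i\langle f_i,\eta'_i(T)\rangle=\rho_N^2+O_T(N^{-1/2}).$$
Since $[V_N]_1\le C$, we can use (4.2) and let $T\to\infty$. We conclude that $V_N$ converges in law to $\mathcal N(0,\rho^2)$ under $\pi_N$, and to $\mathcal N(\rho^2,\rho^2)$ under $\boldsymbol\nu P_t$.

**Step 5: conclusion.** By (4.7), the $\Lambda_N$ are uniformly integrable under $\pi_N$. Let $(\Lambda,V)$ be a subsequential limit in law of $(\Lambda_N,V_N)$. For bounded continuous $\varphi$, Step 4 gives
$$E[\Lambda\varphi(V)]=E[e^{V-\rho^2/2}\varphi(V)],$$
so $E[\Lambda\mid V]=e^{V-\rho^2/2}$.

On the other hand, (4.7) implies $E[(\Lambda-\alpha)_+]\le E[(e^{V-\rho^2/2}-\alpha)_+]$. Integrating over $\alpha>0$ gives $E[\Lambda^2]\le E[E[\Lambda\mid V]^2]$. Hence $\Lambda=e^{V-\rho^2/2}$ almost surely, which proves the LAN expansion. Finally,
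$$\|\boldsymbol\nu P_t-\pi_N\|_{\rm TV}=\int(\Lambda_N-1)_+\,d\pi_N\to\Psi_1(\rho)=\operatorname{erf}(\rho/\sqrt8).\qquad∎$$

### 4.2 Proof of Theorem 2.3

We have $\sqrt N\,\vartheta(t_N+s)\to(2\gamma)^{-\kappa}e^{-\gamma s}$. Condition (B) therefore follows from Lemma 3.3(1), uniformly over product laws.

By convexity, $d_N(t)$ is also the supremum of $\|\boldsymbol\nu P_t-\pi_N\|_{\rm TV}$ over product laws. Theorem 2.2 holds for arbitrary sequences of such laws, so
$$d_N(t_N+s)-\operatorname{erf}\Big(\sup_{\boldsymbol\nu}\rho_N(t_N+s,\boldsymbol\nu)/\sqrt8\Big)\to0 .\tag{4.8}$$
The supremum in (4.8) may be taken either over all product laws or over Dirac masses. By Lemma 2.1, $\rho_N^2$ is comparable to
$$N\|\mu_t-\mu_\infty\|_{L^2}^2+\sum_i\|\nu_i(t)-\mu_t\|^2_{L^2}.$$
Lemma 3.3(1) gives $\rho_N\le C\sqrt N\,\vartheta(t)$, which proves the upper bound.

For the lower bound, let $\mathcal A_*\in\{\mathcal A,\mathcal A_0\}$ be an operator that has a Jordan block of size $\kappa+1$ at an eigenvalue with real part $-\gamma$. Let $\phi$ be the real part of a generalized eigenvector of maximal order, chosen real if the eigenvalue is real. Then $\|e^{t\mathcal A_*}\phi\|_{L^2}\ge c_0\vartheta(t)$ for large $t$. For a non-real eigenvalue, this holds because the real and imaginary parts of an eigenvector are linearly independent. Fix a small $\varepsilon>0$.

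* If $\mathcal A_*=\mathcal A$, take $\nu_i=\mu_\infty+\varepsilon\phi$ for all $i$. Lemma 3.3(2) gives $\|\mu_t-\mu_\infty\|_{L^2}\ge(c_0\varepsilon-C\varepsilon^2)\vartheta(t)$.
* If $\mathcal A_*=\mathcal A_0$, take $\nu_i=\mu_\infty+(-1)^i\varepsilon\phi$, except that $\nu_N=\mu_\infty$ when $N$ is odd. Then $\mu_t=\mu_\infty$, and $\nu_i(t)-\mu_t=\pm\varepsilon e^{t\mathcal A_0}\phi$ for at least $N-1$ indices.

In both cases $\rho_N\ge c_1\sqrt N\,\vartheta(t)$ for large $t$, and the lower bound follows from (4.8).

Finally, suppose that $-\gamma$ is the only eigenvalue with real part $-\gamma$. Let $(u^1(\mu_0),u^2(\mu_0,\nu_0))$ be the limit in Lemma 3.3(1). It is weakly continuous in $(\mu_0,\nu_0)$, being a uniform limit of continuous maps. For a deterministic configuration with empirical measure $\mu$, the ratio $\rho_N^2/(N\vartheta(t)^2)$ converges as $t\to\infty$, uniformly in the configuration and in $N$, to
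$$J(\mu)=\langle\mathcal C^{-1}u^1(\mu),u^1(\mu)\rangle+\iint\frac{u^2(\mu,\delta_y)(x)^2}{\mu_\infty(x)}\,dx\,\mu(dy).$$
The function $J$ is continuous on a compact space in which empirical measures become dense. Therefore (4.8) gives the last assertion with $A_1=A_2=(2\gamma)^{-\kappa}(\max J/8)^{1/2}$. ∎

## A Estimates for the limit equation

### A.1 Proof of Lemma 2.1

We have $L_{\mu_\infty}(fg)=fL_{\mu_\infty}g+gL_{\mu_\infty}f+\nabla f\cdot a\nabla g$. Integrating against $\mu_\infty$ shows that the map $\mathcal M f=\mu_\infty f$ satisfies
$$\mathcal A_0\mathcal M+\mathcal M\mathcal A_0^*=-\Gamma .$$
Inserting this into the definition of $\mathcal C_0$ gives $\mathcal C_0=\mathcal M$. It follows that
$$\Gamma=-(\mathcal A\mathcal C_0+\mathcal C_0\mathcal A^*)+B\mathcal C_0+\mathcal C_0B^*,$$
and hence
$$\mathcal C=\mathcal C_0+\int_0^\infty e^{s\mathcal A}(B\mathcal C_0+\mathcal C_0B^*)e^{s\mathcal A^*}ds .$$

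Because $B$ has a smooth kernel and (2.2) holds, the integral maps each Sobolev space continuously into every other. Thus $\mathcal C:H^k/\mathbb R\to H^k_0$ is a compact perturbation of an isomorphism, and its kernel consists of smooth functions. It is symmetric, and
$$\langle f,\mathcal Cf\rangle=\int_0^\infty\!\!\int\big|\sigma^\top\nabla e^{s\mathcal A^*}f\big|^2d\mu_\infty\,ds .$$
This quantity vanishes only for constant $f$. The Fredholm alternative completes the proof. ∎

### A.2 Proof of Lemma 3.3

The operators $L_{\mu_t}$ are uniformly elliptic, and their coefficients are bounded in every $C^r$, uniformly over solutions. Consider $\partial_tw=(L^*_{\mu_t}+R_t)w+g$, where $R_t$ is uniformly bounded on $H^k$. On a time interval of length at most one, the standard energy estimate reads
$$\sup_t\|w_t\|^2_{H^k}+\int\|w_t\|^2_{H^{k+1}}dt\le C_k\Big(\|w_{\rm init}\|^2_{H^k}+\int\|g_t\|^2_{H^{k-1}}dt\Big).\tag{A.1}$$
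Repeated use of (A.1) gives parabolic smoothing. In particular, $\mu_t$ and $\nu_t$ are bounded in every $H^k$, uniformly over $t\ge1/2$ and the initial data. Solutions depend weakly continuously on their initial data [24]. By compact embedding, $(\mu_0,\nu_0)\mapsto u_t$ is therefore continuous into $H^k$ for $t\ge1$.

Below, $\|\cdot\|$ is the $H^k$ norm and $c\in(0,\gamma)$ is fixed.

**A linear estimate.** Let $w$ be a pair of zero-mass functions solving $\partial_tw=(\mathbb A+E_t)w$ for $t\ge m$, where $m\in\{0,1\}$. Assume that $\mathbb A+E_t$ has, on pairs, the form considered in (A.1). Put
$$\varepsilon_n=\sup_{n\le t\le n+1}\|E_t\|_{H^{k+1}\to H^{k-1}} .$$
Apply (A.1) first to $w$ and then to $w_t-e^{(t-n)\mathbb A}w_n$. For $n\le t\le n+1$, this gives
$$\|w_t\|\le C\|w_n\|,\qquad \|w_t-e^{(t-n)\mathbb A}w_n\|\le C\varepsilon_n\|w_n\|.\tag{A.2}$$
Put $r_j=w_{j+1}-e^{\mathbb A}w_j$, so that $\|r_j\|\le C\varepsilon_j\|w_j\|$. With $n=\lfloor t\rfloor$,
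$$w_t=e^{(t-m)\mathbb A}w_m+\sum_{j=m}^{n-1}e^{(t-j-1)\mathbb A}r_j+O(\varepsilon_n\|w_n\|).\tag{A.3}$$
We have $\vartheta(t-j-1)\vartheta(j)\le C(1+j)^\kappa\vartheta(t)$. If $\varepsilon_j\le Ce^{-cj}$, the discrete Gronwall inequality applied to $\|w_n\|/\vartheta(n)$ therefore gives
$$\|w_t\|\le C\vartheta(t)\|w_m\|.\tag{A.4}$$

**Points 1 and 2.** The pair $u$ solves such an equation with
$$E_tw=(L^*_{\mu_t}-L^*_{\mu_\infty})w+\Big(\int_0^1\big(L'_{\mu_\infty+r(\mu_t-\mu_\infty)}-L'_{\mu_\infty}\big)[w^1]^*\mu_\infty\,dr,\ 0\Big).$$
The equation for the first component $u^1$ is closed. The first inequality of (A.2), applied to that component, gives $\varepsilon_n\le C\|u^1_n\|$.

Choose an equivalent norm in which $\|e^{\mathcal A}\|<e^{-c}$. By (A.2), the time-one map contracts a small open ball around $\mu_\infty$ toward its center by the factor $e^{-c}$. By (A2) and the uniform bounds in $H^{k+1}$, every trajectory enters this ball at some positive integer time. Entering it at a given time is an open condition on $\mu_0$. Since the space of probability measures is compact, the entrance time is uniformly bounded.

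Thus $\varepsilon_n\le Ce^{-cn}$ for $n\ge1$, uniformly in the initial data, and (A.4) proves the bound in Point 1.

If $-\gamma$ is the only leading eigenvalue, then $e^{t\mathbb A}/\vartheta(t)$ converges in operator norm. After division by $\vartheta(t)$, the $j$-th summand in (A.3) is bounded by $C(1+j)^\kappa e^{-cj}$, and it converges uniformly in the initial data. This proves the rest of Point 1.

If $\|u_0\|$ is small, then $\varepsilon_j\le Ce^{-cj}\|u_0\|$ for all $j\ge0$. Point 2 follows from (A.3) and (A.4) with $m=0$.

**Point 3.** For $s\le1$, Lemma 3.2(2) gives
$$|\langle\varphi,\eta_i(s)\rangle|\le C(\zeta_i+\bar\zeta)\sup|\nabla\varphi| .$$
On $[1/2,1]$, the source $L'_{\mu_s}[\bar\eta]^*\nu_i(s)$ in (3.4) is therefore $O(\bar\zeta)$ in every Sobolev norm. Parabolic smoothing yields $\|\eta_i(1)\|\le C(\zeta_i+\bar\zeta)$.

For $t\ge1$, the pair $w=(\bar\eta,\eta_i-\bar\eta)$ solves $\partial_tw=(\mathbb A+E_t)w$ with
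$$E_tw=(L^*_{\mu_t}-L^*_{\mu_\infty})w+\big(L'_{\mu_t}[w^1]^*\mu_t-Bw^1,\ L'_{\mu_t}[w^1]^*(\nu_i(t)-\mu_t)\big).$$
Point 1, used with a larger Sobolev index, gives $\varepsilon_n\le C\vartheta(n)$. The assertion follows from (A.4). ∎

## B Proof of Lemma 3.2

We use synchronous coupling as in [24], together with two elementary estimates.

First, suppose that processes $Y^i$ with bounded $L^p$ norms satisfy
$$\|Y^i_t\|_p^2\le c_i^2+C_T\int_0^t\Big(\|Y^i_s\|_p^2+\frac1N\sum_j\|Y^j_s\|_p^2\Big)ds .$$
Gronwall's inequality, applied first to the average over $i$ and then to each $i$, gives
$$\|Y^i_t\|_p^2\le C_T\Big(c_i^2+\frac1N\sum_jc_j^2\Big).\tag{B.1}$$
In each application below, the hypothesis follows from the Burkholder–Davis–Gundy inequality and the boundedness of the derivatives of $b$, $\sigma$ and $K$.

Second, suppose that $\|\sup_x|g_j(x,\omega^j)|\|_p\le c_j$, and put $\hat g_j(x)=E[g_j(x,\omega^j)]$. Then
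$$\Big\|\frac1N\sum_j\big(g_j(\bar X^i_s,\omega^j)-\hat g_j(\bar X^i_s)\big)\Big\|_p\le\frac CN\Big(\sum_jc_j^2\Big)^{1/2}.\tag{B.2}$$
Indeed, given $\omega^i$, the terms with $j\ne i$ are independent and centered, so the Marcinkiewicz–Zygmund inequality applies. The term $j=i$ contributes at most $2c_i/N$.

**Point 1.** Since $\mu_s=N^{-1}\sum_j\nu_j(s)$, estimate (B.2) gives
$$\Big\|\frac1N\sum_jK(\bar X^i_s,\bar X^j_s)-K(\bar X^i_s,\mu_s)\Big\|_p\le CN^{-1/2}.$$
Thus (B.1) applies to $X^i-\bar X^i$ with $c_i=C_TN^{-1/2}$. It follows also that
$$\|K(X^i_s,\mu^N_s)-K(\bar X^i_s,\mu_s)\|_p\le C_TN^{-1/2},\tag{B.3}$$
and the same bound holds with $\partial_1K$ in place of $K$. Deleting one atom changes $K(x,\mu^N_s)$ by at most $C/N$. Hence (B.1) applies to $(X^i-X^{[j],i})_{i\ne j}$ with $c_i=C_T/N$.

**Point 2.** Write $\mathsf v=(b,\sigma)$, regarded as a function on $\mathbb T^d\times\mathbb R^q$, and $d\hat W^i=(ds,dW^i)$. Differentiating the equation for $X^\lambda$ gives $Z^i_0=z^i$ and
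$$dZ^i=\Big\{\partial_1\mathsf v\,Z^i+\partial_2\mathsf v\Big[\partial_1K(X^i,\mu^N)Z^i+\frac1N\sum_j\partial_2K(X^i,X^j)Z^j\Big]\Big\}d\hat W^i+\sigma h_i(s,\bar X^i)\,ds .$$
Here $\sigma$ and the derivatives of $\mathsf v$ are evaluated at $(X^i,K(X^i,\mu^N))$. Define $\bar Z^i$ by $\bar Z^i_0=z^i$ and
$$d\bar Z^i=\Big\{\partial_1\mathsf v\,\bar Z^i+\partial_2\mathsf v\big[\partial_1K(\bar X^i,\mu_s)\bar Z^i+K(\bar X^i,\bar\eta(s))\big]\Big\}d\hat W^i+\sigma h_i(s,\bar X^i)\,ds .$$
The coefficients are now evaluated at $(\bar X^i,K(\bar X^i,\mu_s))$, and
$$K(x,\bar\eta(s))=\frac1N\sum_jE\big[\partial_2K(x,\bar X^j_s)\bar Z^j_s\big].$$

This linear system has bounded coefficients, so Picard iteration gives a unique solution. Since $\bar\eta$ is deterministic, $\bar Z^i$ depends only on $\omega^i$. Treating the term that contains $\bar\eta$ as a source, we obtain
$$\|\bar Z^i_t\|_p\le C_T\zeta_i+C_T\Big(\int_0^tm_s^2\,ds\Big)^{1/2},\qquad m_s=\frac1N\sum_j\|\bar Z^j_s\|_p .$$
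Averaging over $i$ and applying Gronwall's inequality gives $m_s\le C_T\bar\zeta$. This proves the first bound.

Now subtract the two equations. The difference $Z-\bar Z$ solves the linear system for $Z$, with zero initial value and with source terms of two kinds.

The first kind is a difference of coefficients multiplied by $\bar Z^i$, by $h_i$, or by an average involving the $\bar Z^j$. By Point 1, (B.3) and Hölder's inequality, its $L^2$ norm is at most $C_TN^{-1/2}(\zeta_i+\bar\zeta)$.

The second kind is a bounded multiple of
$$\frac1N\sum_j\partial_2K(\bar X^i,\bar X^j)\bar Z^j-K(\bar X^i,\bar\eta).$$
By (B.2), its $L^2$ norm is at most $C_TN^{-1}(\sum_j\zeta_j^2)^{1/2}$.

Applying (B.1) and summing over $i$ proves the second bound.

**Point 3.** For $0\le\lambda\le1$, the derivative $\partial_\lambda X^\lambda$ solves a linear system of the same type, with an additional bounded coefficient coming from $\lambda\sigma h_i$. Its initial values and sources are $O(\zeta)$, so (B.1) gives $\|\partial_\lambda X^{\lambda,i}_s\|_p\le C_T\zeta$ for every $p$.

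The second derivative solves the same linear system with zero initial value. Its sources are bounded multiples of products of two factors, each of which is $h_i$ or a component of $\partial_\lambda X^\lambda$, or are averages of such products. They are $O_T(\zeta^2)$ in every $L^p$. Hence $\|\partial^2_\lambda X^{\lambda,i}_s\|_p\le C_T\zeta^2$, and Taylor's formula proves the claim.

**Point 4.** Let $Y^\lambda$ start at $\xi^i+\lambda z^i$ and solve
$$dY^\lambda=b(Y^\lambda,\mu_s+\lambda\bar\eta)\,ds+\sigma(Y^\lambda,\mu_s+\lambda\bar\eta)\big(dW^i+\lambda h_i(s,\bar X^i)\,ds\big).$$
Then $Y^0=\bar X^i$ and $\partial_\lambda Y^\lambda|_{\lambda=0}=\bar Z^i$. By Itô's formula,
$$\frac d{ds}E[\varphi(Y^\lambda_s)]=E\Big[L_{\mu_s+\lambda\bar\eta}\varphi(Y^\lambda_s)+\lambda\nabla\varphi(Y^\lambda_s)\cdot\sigma(Y^\lambda_s,\mu_s+\lambda\bar\eta)\,h_i(s,\bar X^i_s)\Big].$$
Differentiating at $\lambda=0$ gives (3.4). ∎
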